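# The admissible duals of all Olshanski–Neretin pairs of infinite symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible admissible representations of every pair $(G,K)$ in Neretin's general class of pairs built from infinite symmetric groups, and we prove that these pairs are of type I. The classification extends to wreath products. In particular, we obtain the analogue of Thoma's theorem for $(\mathfrak S_\infty^d,\operatorname{diag})$ for all $d$, and we prove Neretin's Schur–Weyl duality conjecture. The main step is to determine the spectrum of a virtual centre of the group algebra.

## 1. Introduction

### 1.1. The problem

Devyatkova and Olshanski [DO] use large-$n$ limits to give the group algebra of the finitary symmetric group $\mathfrak S_\infty$ a centre that separates its irreducible tame representations. Tame representations are the "compact" case of Olshanski's theory, whose main subject is admissible representations of pairs $G\supset K$. We classify these for the following pairs.

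Fix a set $C$ of colours and a group $Q$, both at most countable. On a first reading one may take $Q=1$. Finite sets are coloured by $C$, and $[S]\in\mathbb Z^{(C)}$ counts the points of $S$ of each colour. An *isomorphism* $S\to T$ is a colour-preserving bijection with a label from $Q$ at each point; labels multiply under composition. Thus $\operatorname{Aut}S$ is a product of groups $Q\wr\mathfrak S_k$.

Fix a finite set $A_0$ and nonempty finite sets $A_j$, $j\in J$, where $J\neq\emptyset$ is at most countable. Let $\Lambda=\mathbb Z^{(J)}$, with basis $\mathbf e_j$ and nonnegative cone $\Lambda_+$. For $n\in\Lambda_+$ put
$$A^n=\bigsqcup_{j\in J}A_j\times\{1,\dots,n_j\},\qquad \Omega_n=A_0\sqcup A^n,\qquad G=\bigcup_n\operatorname{Aut}\Omega_n .$$
The sets $A_j\times\{i\}$ are the *cells of type $j$*. Let $K\cong\bigoplus_J\mathfrak S_\infty$ be the subgroup permuting cells of equal type, and let $K_n\subset K$ be the pointwise stabilizer of $\Omega_n$. A unitary representation of $G$ on $H$ is *admissible* if $\bigcup_nH^{K_n}$ is dense.

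For $Q=1$ and finite $C,J$, these are Neretin's general pairs [N2, §2]. His variants in which $K$ is a wreath product are treated in §6.2. A single cell type consisting of $d$ points of distinct colours, with $A_0=\emptyset$, gives $(\mathfrak S_\infty^d,\operatorname{diag})$.

### 1.2. Earlier results

- The case $d=1$ (tame representations) is due to Lieberman [Li].
- For $d=2$, the spherical functions are given by Thoma's theorem [Th]. Olshanski [Ol] proved type I and constructed a large family of irreducible representations, and Okounkov [Ok] completed the classification. Their work also covers the two pairs with hyperoctahedral $K$.
- Young subgroups (one colour, one-point cells) were treated by Nessonov [Nes]. Devyatkova [De] recently gave another proof.
- Characters of wreath products ($d=2$, spherical case) were found in [HH, DN].

In these cases the double cosets are essentially one-dimensional objects. For $d=3$ they are triangulated surfaces [N1]. Neretin described the double cosets in general [N2] and constructed spherical representations in super tensor products and Fock spaces [N1, N5].

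To my knowledge, neither the spherical functions nor the type I property were known for any $d\ge3$. The description of all spherical representations for $d=3$ is the subject of a conjecture in [N3, §3]. Schur–Weyl duality for the tensor construction is conjectured in [N4, §5].

### 1.3. The construction

*Graded* means $\mathbb Z_2$-graded, and tensor factors are permuted with the Koszul sign rule. A *species* $V$ assigns, functorially, a graded Hilbert space $V(B)$ to each nonempty finite set $B$ and an even unitary to each isomorphism. Put
$$\mathcal F(S)=\mathcal F_V(S)=\bigoplus_{P}\ \bigotimes_{B\in P}V(B),\qquad \mathcal F(\emptyset)=\mathbb C,$$
where $P$ runs over the set partitions of $S$. Union of partitions defines an isometric, associative, supercommutative product $\mathcal F(S)\otimes\mathcal F(T)\to\mathcal F(S\sqcup T)$.

A *vacuum* $\omega=(V,(\xi_j)_{j\in J})$ is a species with even unit vectors $\xi_j\in\mathcal F(A_j)$. It is *minimal* if no proper closed graded subspecies $V'$ satisfies $\xi_j\in\mathcal F_{V'}(A_j)$ for all $j$. An isomorphism of vacua is a natural even unitary $u:V\to V'$ such that $\mathcal F(u)\xi_j=\chi_j(u)\xi_j'$ for some $\chi_j(u)\in\mathbb T$.

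Let $\Gamma_\omega$ be the automorphism group of $\omega$, with the strong operator topology. The torus $\mathbb T^C$ maps to its centre, with $t$ acting on $V(B)$ by $t^{[B]}$. In an irreducible unitary representation $\tau$ of $\Gamma_\omega$, this torus acts by a character $t^{\operatorname{wt}\tau}$.

Let $U$ be a finite set and $\sigma$ a unitary representation of $\operatorname{Aut}U$. Extend $\sigma$ to a functor $R\mapsto W(R)$ on finite sets, with purely even values and $W(R)=0$ for $R\not\cong U$. Put
$$\mathcal F^\sigma(S)=\bigoplus_{R\subset S}W(R)\otimes\mathcal F(S\setminus R),\qquad \mathcal H(\omega,\sigma)=\varinjlim\mathcal F^\sigma(\Omega_n).$$
The isometries in this Hilbert direct limit multiply by $\xi_j$ on each new cell of type $j$. The group $G$ acts on $\mathcal H(\omega,\sigma)$. It commutes with $\Gamma_\omega$, which acts on $\mathcal F^\sigma(\Omega_n)$ by $\chi(u)^{-n}\mathcal F(u)$, where $\chi^n=\prod_j\chi_j^{n_j}$. For irreducible $\tau$, define
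$$T(\omega,\sigma,\tau)=\operatorname{Hom}_{\Gamma_\omega}\bigl(\tau,\mathcal H(\omega,\sigma)\bigr).$$

### 1.4. Results

**Theorem 1.** *Let $\omega$ range over minimal vacua.*

*(a) The group $\Gamma_\omega$ is compact. For $\sigma\ne0$, the representation $T(\omega,\sigma,\tau)$ is nonzero if and only if*
$$\operatorname{wt}\tau+[U]=[A_0].\tag{1}$$
*In that case it is admissible, and its commutant is isomorphic to that of $\sigma$.*

*(b) The irreducible admissible representations of $(G,K)$ are exactly the $T(\omega,\sigma,\tau)$ satisfying (1) with $\sigma$ irreducible. Two of them are equivalent if and only if their data $(\omega,U,\sigma,\tau)$ are isomorphic.*

*(c) Every admissible factor representation is some $T(\omega,\sigma,\tau)$ with $\sigma$ a factor representation. Hence $(G,K)$ is of type I when $Q$ is finite.*

**Theorem 2.** *Let $(G,K)=(\mathfrak S_\infty^d,\operatorname{diag})$.*

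*(a) The spherical functions of irreducible representations are exactly the functions*
$$g\mapsto\langle g\,\xi^n,\xi^n\rangle\quad(g\in\mathfrak S_n^d),\qquad \xi\in\bigoplus_P\bigotimes_{B\in P}V_B .$$
*Here the $V_B$, $\emptyset\neq B\subset\{1,\dots,d\}$, are graded Hilbert spaces, $P$ runs over partitions of $\{1,\dots,d\}$, the vector $\xi$ is even of norm one, and $\xi^n\in\mathcal F(\Omega_n)$. The minimal data are unique up to even unitaries of the $V_B$.*

*(b) These functions form exactly the pointwise closure of those given by finite-dimensional super tensors $\xi\in V_1\otimes\dots\otimes V_d$.*

*(c) Let $\xi\in V_1\otimes\dots\otimes V_d$ be an even unit vector lying in no smaller product of closed graded subspaces. On $(V_1\otimes\dots\otimes V_d,\xi)^{\otimes\infty}$, the group $G$ and the stabilizer of $\xi$ in $\prod_cU_{\rm even}(V_c)$ generate each other's commutants.*

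Part (c) is the duality conjectured in [N4].

The proof starts from the Olshanski–Neretin semigroup method, which we enlarge to a symmetric tensor category (§2). This category has no duals. We show that, after a von Neumann completion, every diagram without through-strands is supported on objects that do have duals (§3). The Doplicher–Roberts theorem applies to those objects, and an identity between support projections forces the sum over set partitions (§4). What remains is described by the groups $\operatorname{Aut}U$ (§5). The shape of the answer resembles Kallenberg's description of rotatable random arrays [Ka], which we do not use.

## 2. Diagrams

### 2.1. The category

The objects of $\mathcal D$ are pairs $x=(S,m)$, with $S$ a finite set and $m\in\Lambda$. A morphism, or *diagram*, $(S,m)\to(T,n)$ is represented by an isomorphism
$$g:S\sqcup A^a\to T\sqcup A^b,\qquad a,b\in\Lambda_+,\quad m+a=n+b.$$
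We call the cells of $A^a$ *created* and those of $A^b$ *annihilated*. Representatives are identified under two moves:

- renumbering the created cells, or the annihilated cells, of one type;
- adjoining a created and an annihilated cell of the same type, matched by the identity.

The composite of $g$ with $g':T\sqcup A^{a'}\to R\sqcup A^{b'}$ is $(g'\sqcup1_{A^b})(g\sqcup1_{A^{a'}})$. Inversion defines an involution $*$. Disjoint union, with addition in $\Lambda$, makes $\mathcal D$ a symmetric tensor category with unit $\mathbf 1=(\emptyset,0)$. We suppress associativity isomorphisms.

Write $X_S=(S,0)$ and $x_n=(\Omega_n,n)$. Creation of cells gives diagrams $c^a:\mathbf 1\to(A^a,a)$ with $(c^a)^*c^a=1$. The diagram $f$ represented by $g$ is
$$f=(1\otimes c^b)^*\,g\,(1\otimes c^a).\tag{2}$$
A *through-strand* of $f$ joins a point $s\in S$ to $g(s)$ when $g(s)\in T$.

An element $g\in\operatorname{Aut}\Omega_N$, with $N\ge m,n$, defines a diagram $[g]_{nm}:x_m\to x_n$. By the two moves, this identifies $\mathcal D(x_m,x_n)$ with $K_n\backslash G/K_m$. For $d=1$, the semigroup $\mathcal D(x_n,x_n)$ is the rook monoid used in [DO].

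A *module* is a $*$-functor from $\mathcal D$ to Hilbert spaces. Module maps are uniformly bounded natural transformations. Diagrams preserve
$$\deg(S,m)=[S]-\sum_jm_j[A_j].$$
A module is *principal* if it vanishes outside degree $[A_0]$. The next statement is the usual multiplicativity theorem [Ol, N2].

**Proposition 3.** *The functor $M\mapsto H(M)=\varinjlim M(x_n)$ is an equivalence from principal modules to admissible representations, and $H(M)^{K_n}=M(x_n)$.*

Here the transition maps are $M([1]_{Nn})$, and $g\in\operatorname{Aut}\Omega_N$ acts by $M([g]_{NN})$.

*Proof.* Let $E_n$ project onto the $K_n$-fixed vectors of a unitary representation $\pi$. Take $g,g'\in\operatorname{Aut}\Omega_N$ with $N\ge l,m,n$. If $k\in K_n$ moves $\Omega_N\setminus\Omega_n$ out of $\Omega_N$, then
$$[g'kg]_{lm}=[g']_{ln}[g]_{nm}.$$
As $N'\to\infty$, the proportion of such $k$ in the finite group $K_n\cap\operatorname{Aut}\Omega_{N'}$ tends to $1$. The average of $\pi$ over this group tends strongly to $E_n$. Hence, for any such $k$,
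$$E_l\pi(g')E_n\pi(g)E_m=E_l\pi(g'kg)E_m.\tag{3}$$
So $[g]_{nm}\mapsto E_n\pi(g)E_m$ is a $*$-functor $M$ on the full subcategory of the $x_n$.

Every $x=(S,m)$ of degree $[A_0]$ has an isometry $v_x$ into some $x_n$: for large $a$, follow $1\otimes c^a$ by an isomorphism $S\sqcup A^a\to\Omega_{m+a}$. Let $M(x)$ be the range of $M(v_xv_x^*)$, and put $M(f)=M(v_yfv_x^*)$ for $f:x\to y$. This shows that restriction to the $x_n$ is an equivalence between principal modules and $*$-functors on that subcategory. If $\pi$ is admissible, then $H(M)=\pi$.

Conversely, given $M$, let $E_n'$ project onto $M(x_n)\subset H(M)$. Then $E'_n\le E_n$, so $H(M)$ is admissible, and $E'_n\pi(g)E'_m=M([g]_{nm})$. By (3),
$$E'_NE_nE'_N=M([1]_{Nn}[1]_{nN})=E'_n\qquad(N\geq n).$$
Thus $E_n=E'_n$. Intertwiners commute with the $E_n$, so they correspond exactly to module maps. ∎

### 2.2. The virtual centre

Let $Z=\mathcal D(\mathbf 1,\mathbf 1)$. For $z\in Z$, the operators $M(z\otimes1_x)$ form a module map $\hat z$ that commutes with all module maps. We say that $M$ has *central character* $\varphi:Z\to\mathbb C$ if $\hat z=\varphi(z)$ for all $z$. By Proposition 3, every admissible factor representation has a central character.

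When $A_0=\emptyset$, these operators are large-$n$ limits in the spirit of [DO]. Let $z=[g]_{00}$, and let $a_n$ be the average of $kgk^{-1}$ over $K\cap\operatorname{Aut}\Omega_n$. For fixed $N$, most $k$ satisfy $[kgk^{-1}]_{NN}=z\otimes1$, so $\pi(a_n)\to\hat z$ weakly. The same argument with two independent elements $k$ gives $\pi(a_n^*a_n)\to\hat z^*\hat z$. Hence the convergence is strong.

### 2.3. Fock modules

Let $\omega$ be a vacuum, and put $M^\sigma_\omega(S,m)=\mathcal F^\sigma(S)$. Let isomorphisms act naturally, let creation of a cell of type $j$ act as multiplication by $\xi_j$, and define $M_\omega^\sigma(f)$ by (2).

The adjoint of creation kills every summand in which the cell is not a union of blocks of the partition, in particular those in which it meets $R$. On the other summands it contracts with $\xi_j$. Therefore creations and annihilations on disjoint cells commute, and they are equivariant under isomorphisms. Creation followed by annihilation on the same cell is the identity. These facts give invariance under the two moves and compatibility with composition. So $M^\sigma_\omega$ is a module.

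The group $\Gamma_\omega$ acts on it by the module maps $\chi(u)^{-m}\mathcal F(u)$. Write $M_\omega$ when $U=\emptyset$ and $\sigma=\mathbb C$. The description of annihilation also gives
$$M_\omega(f\otimes f')(vv')=M_\omega(f)v\cdot M_\omega(f')v'.\tag{4}$$
All the modules $M_\omega^\sigma$ have the central character
$$\varphi_\omega(z)=\langle g\,\xi^a,\xi^a\rangle,\qquad z\text{ represented by }g\in\operatorname{Aut}A^a,\tag{5}$$
where $\xi^a$ is the product of the $\xi_j$ over the cells of $A^a$.

## 3. The discrete part of an object

Fix the central character $\varphi$ of some nonzero module. From now on, "weak" means $\sigma$-weak.

### 3.1. Completion

Let $\mathbf M$ be the direct sum of representatives of all cyclic modules with central character $\varphi$. Let $\mathcal C(x,y)$ be the weakly closed span of $\mathbf M(\mathcal D(x,y))$. Every module with central character $\varphi$ is a sum of cyclic modules, so it embeds in a multiple of $\mathbf M$. It therefore extends uniquely to a normal $*$-functor on $\mathcal C$, and module maps remain natural.

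This applies to $\mathbf M(-\otimes y)$ and $\mathbf M(y\otimes-)$. Hence $\otimes$ extends to $\mathcal C$ and is weakly continuous in each variable. The symmetric tensor identities extend by continuity, one variable at a time. If $M(y)\ne0$, then $M(-\otimes y)$ is nonzero at $\mathbf 1$. Thus $\mathbf M(\mathbf 1)\neq0$ and $\operatorname{End}\mathbf 1=\mathbb C$.

Adjoin finite direct sums and ranges of projections, and keep the name $\mathcal C$. Its endomorphism algebras are von Neumann algebras. Modules with central character $\varphi$ extend to the new objects.

An object $D$ is *rigid* if it has a dual. This means that there are $\eta:\mathbf 1\to D\otimes\bar D$ and $\varepsilon:\bar D\otimes D\to\mathbf 1$ with
$$(1\otimes\varepsilon)(\eta\otimes1)=1_D,\qquad(\varepsilon\otimes1)(1\otimes\eta)=1_{\bar D}.$$
We use the following standard facts about $C^*$-tensor categories with $\operatorname{End}\mathbf 1=\mathbb C$ [LR, §§2–3]. Rigid objects are closed under duals, tensor products, finite sums and subobjects. Morphism spaces between them are finite-dimensional, so each rigid object is a finite sum of irreducible ones. Denote their full subcategory by $\mathcal R$.

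Call a projection rigid if its range is rigid. By polar decomposition, the range projection of any morphism from a rigid object is rigid. So the rigid projections in $\operatorname{End}X$ are directed upwards. Let $p_X$ be their supremum. For $f:X\to Y$, the same observation gives $fp_X=p_Yfp_X$. Applying this also to $f^*$ yields
$$fp_X=p_Yf.\tag{6}$$

### 3.2. Zigzags

A *zigzag* is a morphism of the form
$$t=(1_X\otimes\varepsilon)(\eta\otimes1_{X'}):X'\to X,\qquad \eta:\mathbf 1\to X\otimes Y,\quad\varepsilon:Y\otimes X'\to\mathbf 1.$$
The composite of a zigzag with any morphism, on either side, is again a zigzag.

**Lemma 4.** *Every zigzag satisfies $t=p_Xt$.*

*Proof.* Let $\delta>0$, and let $v:D\to X$ be an isometry onto the spectral projection of $tt^*$ for $[\delta,\infty)$. Then
$$1_D=v^*\,t\,t^*v\,(v^*tt^*v)^{-1}$$
is a zigzag, say $1_D=(1\otimes\varepsilon)(\eta\otimes1)$ with new $\eta,\varepsilon$.

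We apply the standard idempotent-splitting argument. Put $q=(\varepsilon\otimes1_Y)(1_Y\otimes\eta)$. The zigzag identity gives $(1_D\otimes q)\eta=\eta$, and hence $q^2=q$. Let $w:\bar D\to Y$ be an isometry onto the range of $q$, so that $ww^*q=q$ and $qw=w$. Then $(1\otimes w^*q)\eta$ and $\varepsilon(w\otimes1)$ satisfy both duality equations.

Thus $vv^*\le p_X$. Now let $\delta\to0$. ∎

**Lemma 5.** *For rigid $D$ and arbitrary $X,Y,X'$:*

*(a) $p_{D\otimes X}=1_D\otimes p_X$;*

*(b) $(p_X\otimes1)\,p_{X\otimes Y}=p_X\otimes p_Y$;*

*(c) $(1_X\otimes p_{Y\otimes X'})(p_{X\otimes Y}\otimes1_{X'})=p_X\otimes p_Y\otimes p_{X'}$.*

*Proof.* (a) The inequality $\ge$ holds because products of rigid objects are rigid. Conversely, let $v:D'\to D\otimes X$ with $D'$ rigid. By duality, $v$ factors through $1_D\otimes w$ for some $w:\bar D\otimes D'\to X$. Since $p_Xw=w$, we get $(1\otimes p_X)v=v$.

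(b) Let $v:D\to X$ be an isometry with $D$ rigid. By (6) and (a), $(vv^*\otimes1)p_{X\otimes Y}=vv^*\otimes p_Y$. Take the supremum.

(c) Take isometries $v:D\to X\otimes Y$ and $w:D'\to Y\otimes X'$ with $D,D'$ rigid. Put
$$t=(1_X\otimes w^*)(v\otimes1_{X'}):D\otimes X'\to X\otimes D'.$$
Choose duality morphisms $r:\mathbf 1\to\bar D\otimes D$ and $s:D'\otimes\bar D'\to\mathbf 1$. Frobenius reciprocity is a bijection that sends $t$ to
$$\tilde t=(1\otimes s)(1_{\bar D}\otimes t\otimes1_{\bar D'})(r\otimes1):X'\otimes\bar D'\to\bar D\otimes X.$$
This is the zigzag with $\eta=(1\otimes v)r$ and $\varepsilon=s(w^*\otimes1)$. By Lemma 4 and (a), $\tilde t=(1\otimes p_X)\tilde t$. Therefore $t=(p_X\otimes1)t$.

Multiply by $1\otimes w$ on the left and by $v^*\otimes1$ on the right, and take suprema. It follows that the left side of (c) is unchanged by multiplication by $p_X\otimes1\otimes1$. Two applications of (b) finish the proof. ∎

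**Lemma 6.** *For $x,y\in\mathcal D$, the weakly closed span $I(x,y)$ of the diagrams without through-strands equals $p_y\,\mathcal C(x,y)$.*

*Proof.* Let $x=(S,m)$ and $y=(T,n)$. If $g:S\sqcup A^a\to T\sqcup A^b$ has no through-strands, it gives identifications $A^a\cong T\sqcup B$ and $A^b\cong B\sqcup S$ for some finite set $B$. These exhibit the diagram as a zigzag with $Y=(B,a-n)$. Lemma 4 gives $I(x,y)\subset p_y\,\mathcal C(x,y)$.

Conversely, a zigzag made from two diagrams has no through-strands. Every object of $\mathcal C$ is a subobject of a finite sum of objects of $\mathcal D$. Approximating first $\eta$ and then $\varepsilon$, we see that $I$ contains all zigzags between objects of $\mathcal D$. Rigid projections are zigzags, so $p_y\in I(y,y)$. Finally, $I$ is closed under composition with arbitrary morphisms. ∎

### 3.3. Set partitions

For $x=(S,m)$ and $B\subset S$, let $p_B\in\operatorname{End}x$ be $p_{X_B}$ tensored with the identity on the remaining factor. Then $p_\emptyset=1$. Also $p_S=p_x$, since $(\emptyset,m)$ is invertible and hence rigid. Lemma 5 gives
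$$p_Bp_{B'}=p_{B\setminus B'}\;p_{B\cap B'}\;p_{B'\setminus B}\le p_{B\cup B'}.\tag{7}$$
In particular, the $p_B$ commute. Define
$$q_B=p_B\prod_{\emptyset\ne B'\subsetneq B}(1-p_{B'}),\qquad \nu_U=\prod_{\emptyset\ne B\subset U}(1-p_B).$$

Let $e$ be a minimal projection of the algebra generated by the $p_B$. By (7), the family $\{B:e\le p_B\}$ is closed under union, intersection and difference. Its minimal nonempty members therefore partition its largest member.

We have $e\le\nu_Up_{S\setminus U}$ exactly when this largest member is $S\setminus U$. For a partition $P$ of $S$, we have $e\le\prod_{B\in P}q_B$ exactly when $P$ is the set of minimal nonempty members. This proves the orthogonal decompositions
$$1_x=\sum_{U\subset S}\nu_U\,p_{S\setminus U},\qquad p_S=\sum_P\prod_{B\in P}q_B,\tag{8}$$
and the relation
$$p_B\,\nu_U\,p_{S\setminus U}=0\quad\text{if }B\cap U\neq\emptyset.\tag{9}$$

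Let $N_U$ be the range of $\nu_U$ in $X_U$. By (6), isomorphisms $U\to U'$ restrict to unitaries $N_U\to N_{U'}$.

**Lemma 7.** *Let $D,D'$ be irreducible rigid objects. Then $\mathcal C(N_U\otimes D,N_{U'}\otimes D')$ is the weakly closed span of the morphisms $\beta\otimes a$, where $\beta:U\to U'$ is an isomorphism and $a\in\mathcal C(D,D')$.*

*Proof.* Being irreducible, $D$ and $D'$ admit isometries $v,v'$ into objects $x=(S,m)$ and $x'=(S',m')$ of $\mathcal D$. The space in question is weakly spanned by the morphisms
$$(\nu_{U'}\otimes v'^*)\,f\,(\nu_U\otimes v),\qquad f\in\mathcal D(X_U\otimes x,\,X_{U'}\otimes x').$$
Suppose one of these is nonzero. Then $\nu_{U'}p_{S'}\,f\,\nu_Up_S\ne0$.

Let $B\subset U\sqcup S$ consist of the inputs that are not on through-strands. Lemma 6 and (6) give $f=fp_B$, so $B\cap U=\emptyset$ by (9). Thus $f=\beta\otimes f_0$, where $\beta$ is an isomorphism of $U$ onto a subset $R\subset U'\sqcup S'$.

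Let $R^c$ be the complement of $R$. Applying (6) to $f_0$ gives $fp_S=p_{R^c}f$. By (9), $U'\subset R$, and so $|U'|\le|U|$. The same argument for $f^*$ gives the reverse inequality. Hence $R=U'$, and the morphism is $\beta\otimes v'^*f_0v$. ∎

## 4. Central characters are vacua

A *fibre functor* on $\mathcal R$ is a $*$-functor $F$ to finite-dimensional graded Hilbert spaces and even maps, with $F(\mathbf 1)=\mathbb C$ and natural even unitaries $F(D)\otimes F(D')\to F(D\otimes D')$ compatible with units, associativity and symmetry. We use the following result.

**Doplicher–Roberts theorem** ([DR]; see [Mü] for this formulation). *Let $\mathcal R$ be a symmetric $C^*$-tensor category with duals, finite sums, subobjects and $\operatorname{End}\mathbf 1=\mathbb C$. It has a fibre functor $F$, unique up to unitary monoidal isomorphism. The group $\Gamma$ of unitary monoidal automorphisms of $F$ is compact, and $F$ is an equivalence from $\mathcal R$ to the finite-dimensional continuous unitary representations of $\Gamma$.*

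The graded statement reduces to the even one by changing the signs of the symmetry, as in [Mü]. The parity of $F(D)$ for irreducible $D$ is necessarily the twist of $D$.

**Proposition 8.** *There is a vacuum $\omega$ with $\varphi=\varphi_\omega$.*

*Proof.* Take a fibre functor $F$ on $\mathcal R$. For $X\in\mathcal C$, define $F(X)$ as the Hilbert direct limit of the $F(D)$ over rigid subobjects $D\subset X$. Morphisms send rigid subobjects into rigid subobjects. So $F$ becomes a $*$-functor on $\mathcal C$, with $F(p_X)=1$.

The tensor structure extends to natural, associative, supercommutative isometries $F(X)\otimes F(Y)\to F(X\otimes Y)$. We claim that the range projection is $F(p_X\otimes p_Y)$. It is the supremum of $F(e\otimes e')$ over rigid projections $e,e'$. For an isometry $v:D\to X\otimes Y$ with $D$ rigid,
$$v^*(e\otimes e')v\longrightarrow v^*(p_X\otimes p_Y)v.$$
The convergence is in norm because $\operatorname{End}D$ is finite-dimensional. Applying $F$ proves the claim.

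Define the species $V(B)=F(q_B)F(X_B)$. By the claim, multiplication maps $\bigotimes_{B\in P}V(B)$ unitarily onto the range of $F(\prod_{B\in P}q_B)$. By (8), it identifies $\mathcal F_V(S)$ with $F(X_S)$, compatibly with products and isomorphisms.

The space $F(\emptyset,\mathbf e_j)$ is a line, since the object is invertible. It is even, since the symmetry on the square of the object is the identity. Choose a unit vector $\ell_j$ in it and write $F(c^{\mathbf e_j})1=\xi_j\ell_j$. Then $\xi_j\in\mathcal F_V(A_j)$ is an even unit vector. For $z=(c^a)^*gc^a\in Z$,
$$\varphi(z)=F(z)=\langle g\,\xi^a,\xi^a\rangle.\qquad∎$$

Let $\Pi_B$ be the projection of $\mathcal F(S)$ onto $\mathcal F(B)\otimes\mathcal F(S\setminus B)$. It selects the partitions in which $B$ is a union of blocks.

**Lemma 9.** *Every vacuum $\omega$ contains a minimal vacuum with the same central character. If $\omega$ is minimal and $\varphi=\varphi_\omega$, then $M_\omega(p_B)=\Pi_B$.*

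*Proof.* Write $M=M_\omega$. For $\emptyset\ne B\subset A_j$, take a Schmidt decomposition
$$\Pi_B\xi_j=\sum_is_i\,\zeta_i\zeta_i',\qquad s_i>0,$$
with homogeneous orthonormal systems $\zeta_i\in\mathcal F(B)$ and $\zeta'_i\in\mathcal F(A_j\setminus B)$. Let $V'$ be the closed subspecies generated by the $V(B)$-components of all these $\zeta_i$, for all $j$ and $B$.

For each partition $P$ and each $B\in P$, the $P$-component of $\xi_j$ has its $B$-factor in $V'(B)$. So $\xi_j\in\mathcal F_{V'}(A_j)$. Any subspecies whose Fock spaces contain the $\xi_j$ has all the $\zeta_i$ in its Fock spaces, and so contains $V'$. Thus $(V',(\xi_j))$ is minimal. It has the same central character by (5).

Now assume $V=V'$. Let $t:X_B\to X_B$ be the diagram that creates a cell of type $j$, exchanges its part $B$ with the input, and annihilates the cell. Using a second copy $B'$ of $B$ and $R=A_j\setminus B$, we have
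$$\langle M(t)v,w\rangle=\langle v_B\,(\xi_j)_{B'\sqcup R},\ w_{B'}\,(\xi_j)_{B\sqcup R}\rangle.$$
Only partitions in which both $B$ and $B'$ are unions of blocks contribute. Therefore
$$M(t)v=\sum_i(-1)^{|\zeta_i|}s_i^2\,\langle v,\zeta_i\rangle\,\zeta_i ,$$
where $|\zeta_i|$ is the parity. Since $t=p_Bt$ by Lemma 6, every $\zeta_i$ lies in the range of $M(p_B)$.

We show by induction on $|S|$ that $M(p_S)=1$ on $\mathcal F(S)$. Formula (4) extends to $\mathcal C$ by weak continuity. By (4), (7) and induction, the range of $M(p_S)$ contains $\mathcal F(B)\otimes\mathcal F(S\setminus B)$ whenever $\emptyset\neq B\neq S$. These spaces span $\mathcal F(S)\ominus V(S)$. The range also contains the images of the $\zeta_i$ under isomorphisms onto $S$, and hence their $V(S)$-components. These are total in $V(S)$, which completes the induction. By (4), it follows that $M(p_B)\ge\Pi_B$ on every $\mathcal F(S)$.

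For the reverse inequality, let $f:X_B\to X_B$ have no through-strands, and apply $f\otimes1_{S\setminus B}$ using (2). After creation, no block meets both a created cell and $S\setminus B$. Every output point of $B$ comes from a created cell, and annihilation only deletes blocks. So the range of $M(f\otimes1)$ lies in that of $\Pi_B$. By Lemma 6, the same holds for $M(p_B)$. ∎

**Theorem 10** (spectrum of the virtual centre). *The map $\omega\mapsto\varphi_\omega$ is a bijection from isomorphism classes of minimal vacua to central characters of nonzero modules. For minimal $\omega$, the group $\Gamma_\omega$ is compact, and $M_\omega$ is an equivalence from $\mathcal R$ to its finite-dimensional unitary representations.*

*Proof.* Isomorphic vacua have equal central characters by (5). Surjectivity follows from Proposition 8 and Lemma 9.

Let $\omega$ be minimal. By Lemma 9, $M_\omega(p_X)=1$, and the product
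$$M_\omega(X)\otimes M_\omega(Y)\to M_\omega(X\otimes Y)$$
has range projection $M_\omega(p_X\otimes1)$. Both statements hold for objects of $\mathcal D$, and hence for their sums and subobjects. So the product is unitary when $X$ is rigid.

For rigid $D$, the duality equation then writes the identity of $M_\omega(D)$ as a product of two Hilbert–Schmidt operators. Hence $M_\omega(D)$ is finite-dimensional, and $M_\omega|_{\mathcal R}$ is a fibre functor.

Let $\omega'$ be another minimal vacuum with the same central character, and let $\theta$ be a unitary monoidal isomorphism between the two fibre functors. Since $M_\omega(p_X)=1$, the spaces $M_\omega(D)$ with $D\subset X$ rigid have dense union in $M_\omega(X)$. The same holds for $\omega'$. Therefore $\theta$ extends uniquely to a natural, multiplicative, unitary isomorphism on $\mathcal C$.

The space $V(S)$ is the orthogonal complement in $\mathcal F(S)$ of all proper products. So $\theta$ restricts to an isomorphism of species $u:V\to V'$. On the lines $M_\omega(\emptyset,m)=\mathbb C$, it acts by a character $\chi^{-m}$ of $\Lambda$. Multiplicativity gives
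$$\theta_{(S,m)}=\chi^{-m}\mathcal F(u).$$
Naturality for $c^{\mathbf e_j}$ says that $\mathcal F(u)\xi_j=\chi_j\xi'_j$. Conversely, each isomorphism of vacua defines a monoidal isomorphism by this formula.

Thus isomorphisms of minimal vacua correspond bijectively to isomorphisms of their fibre functors. Uniqueness of the fibre functor gives $\omega\cong\omega'$. Taking $\omega'=\omega$ gives a continuous bijective homomorphism from the compact group $\Gamma$ onto $\Gamma_\omega$, which is therefore a topological isomorphism. ∎

## 5. Proof of Theorem 1

Fix a minimal $\omega$, and work with $\varphi=\varphi_\omega$. Let $U$ run over representatives of the isomorphism classes of finite sets. Let $D$ run over representatives of the irreducible rigid objects. By Theorem 10, $\tau=M_\omega(D)$ then runs once over the irreducible representations of $\Gamma_\omega$.

**Proposition 11.** *The functor*
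$$M\longmapsto\bigl(M(N_U\otimes D)\bigr)_{U,D}$$
*is an equivalence from modules with central character $\varphi$ to families of unitary representations of the groups $\operatorname{Aut}U$. The module*
$$M^{\sigma,\tau}=\operatorname{Hom}_{\Gamma_\omega}(\tau,M^\sigma_\omega)$$
*corresponds to the family that equals $\sigma$ at the index $(U,D)$ with $M_\omega(D)\cong\tau$ and is zero elsewhere.*

*Proof.* *Full faithfulness.* A maximal orthogonal family of irreducible rigid projections in $X$ sums to $p_X$. Indeed, a nonzero remainder would have nonzero product with some rigid projection, and the range of that product would be rigid. By (8), every $x\in\mathcal D$ therefore admits isometries $v_i:Y_i\to x$ with $\sum_iv_iv_i^*=1$, where each $Y_i$ has the form $N_U\otimes D$.

Let $\theta_Y:M(Y)\to M'(Y)$ be a uniformly bounded family of $\operatorname{Aut}U$-intertwiners on these objects. By Lemma 7, it commutes with all morphisms between them. Any module map extending it must be
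$$\theta_x=\sum_iM'(v_i)\,\theta_{Y_i}\,M(v_i^*).$$
This formula does define a module map. Given $f:x\to y$ and the corresponding isometries $w_k$ into $y$, naturality follows because $\theta$ commutes with every $w_k^*fv_i$.

*Evaluation of $M_\omega^\sigma$.* Let $x=(S,m)$, and let $f:x\to x$ be a diagram without through-strands. On the $R$-summand of $\mathcal F^\sigma(T\sqcup S)$, the diagram $1_T\otimes f$ acts by zero if $R$ meets $S$. Otherwise it acts by
$$1_{W(R)}\otimes M_\omega(1_{T\setminus R}\otimes f).$$
By weak continuity, the same holds for all $f\in I(x,x)$. In particular, by Lemmas 6 and 9, $p_B$ acts on the $R$-summand as zero if $R$ meets $B$, and as $1\otimes\Pi_B$ otherwise.

Realize $D$ by a rigid projection in some $x$, and apply the same description to that projection. This gives
$$M^\sigma_\omega(X_{U'}\otimes D)=\bigoplus_{R\subset U'}W(R)\otimes\mathcal F(U'\setminus R)\otimes M_\omega(D).$$
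On a summand with $R\ne U'$ we have $p_{U'\setminus R}=1$, so $\nu_{U'}=0$. On the summand $R=U'$ we have $\nu_{U'}=1$. Hence
$$M^\sigma_\omega(N_{U'}\otimes D)=W(U')\otimes M_\omega(D)$$
as a representation of $\operatorname{Aut}U'\times\Gamma_\omega$. This proves the assertion about $M^{\sigma,\tau}$. Taking direct sums gives essential surjectivity. ∎

An element $t\in\mathbb T^C$ acts on $M_\omega^\sigma(x)$ by $t^{\deg x-[U]}$. So $M^{\sigma,\tau}$ is concentrated in degree $\operatorname{wt}\tau+[U]$. It is nonzero for $\sigma\neq0$ by Proposition 11.

If (1) fails, this module vanishes on every $x_n$, and $T(\omega,\sigma,\tau)=0$. If (1) holds, it is principal, and $H(M^{\sigma,\tau})=T(\omega,\sigma,\tau)$. Propositions 3 and 11 show that this representation is nonzero and admissible, and identify its commutant with that of $\sigma$. Together with Theorem 10, this proves (a).

An admissible factor representation has a central character. By Theorem 10, this character determines a minimal vacuum $\omega$ uniquely up to isomorphism. By Proposition 11, the module of the representation is a sum $\bigoplus_{U,\tau}M^{\sigma_{U,\tau},\tau}$ with uniquely determined $\sigma_{U,\tau}$. Its commutant is the product of their commutants. So exactly one $\sigma_{U,\tau}$ is nonzero, and it is a factor representation. It is irreducible exactly when the original representation is. This proves (b) and (c). ∎

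For finite $Q$, the proof also shows that every admissible representation with a central character is a discrete direct sum of irreducibles. For $d=1$ this is Lieberman's complete reducibility theorem.

## 6. Consequences

### 6.1. Spherical functions and the proof of Theorem 2

Let $A_0=\emptyset$. By Proposition 3, the $K$-fixed subspace of $T(\omega,\sigma,\tau)$ is $M^{\sigma,\tau}(\mathbf 1)$. This is nonzero exactly when $U=\emptyset$ and $\tau$ is trivial. So, for every such pair, the irreducible spherical functions are the functions (5), one for each isomorphism class of minimal vacua.

**(a)** For $(\mathfrak S_\infty^d,\operatorname{diag})$, the species of a minimal vacuum vanishes on sets that do not embed in the cell. It is therefore just a family $(V_B)$. The phase of $\xi$ can be absorbed by $\mathbb T^d$. This proves (a).

**(b)** First we show that the set of irreducible spherical functions is closed. A pointwise limit $\varphi$ is positive definite, $K$-biinvariant, and multiplicative on $Z=K\backslash G/K$. Its GNS representation is admissible, with cyclic $K$-fixed unit vector $v$. The $K$-fixed subspace is the closed span of the vectors $\hat zv$, and
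$$\|\hat zv-\varphi(z)v\|^2=\varphi(z^*z)-|\varphi(z)|^2=0.$$
So that subspace is $\mathbb Cv$, and the representation is irreducible.

For density, approximate $\xi$ in norm, so that all $V_B$ may be assumed finite-dimensional. Choose finite-dimensional graded spaces $Y_c$ and even isometries $\iota_B:V_B\to\bigotimes_{c\in B}Y_c$. Let $\delta_0,\dots,\delta_N$ be an orthonormal basis of the even space $\mathbb C^{N+1}$. Put
$$h_B=\delta_0\quad(|B|=1),\qquad h_B=N^{-1/2}\sum_{s=1}^N\delta_s^{\otimes B}\quad(|B|\ge2).$$
The maps $v\mapsto\iota_Bv\otimes h_B$ extend to equivariant, multiplicative maps
$$\theta_N:\mathcal F(S)\to\bigotimes_{s\in S}\bigl(Y_{\operatorname{colour}(s)}\otimes\mathbb C^{N+1}\bigr).$$
They are isometric on each partition summand.

For $P\neq P'$, consider the inner product of $\bigotimes_{B\in P}h_B$ and $\bigotimes_{B\in P'}h_B$. It is zero if $P$ and $P'$ have different singletons. Otherwise it equals $N^{k-(l+l')/2}$, where $l,l',k$ count the non-singleton blocks of $P$, $P'$ and their join. We have $k\le\min(l,l')$, and $k=l=l'$ would force $P=P'$. So the inner product is at most $N^{-1/2}$.

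Hence $\theta_N^*\theta_N\to1$ on each $\mathcal F(S)$. The spherical functions of the super tensors $\theta_N\xi/\|\theta_N\xi\|$ therefore converge to that of $\xi$.

**(c)** Take $V_B=0$ for $|B|\ge2$. The resulting vacuum is minimal, and the infinite tensor product is $\mathcal H(\omega,\mathbb C)$ with $U=\emptyset$. It decomposes as
$$\bigoplus_\tau\ \tau\otimes T(\omega,\mathbb C,\tau).$$
By Theorem 1, the nonzero second factors are irreducible and pairwise inequivalent. So $G$ and $\Gamma_\omega$ generate each other's commutants. Finally, $\Gamma_\omega$ is generated by the stabilizer of $\xi$ and by $\mathbb T^d$, and $\mathbb T^d$ acts trivially. ∎

### 6.2. Larger subgroups $K$

Choose subgroups $L_j\subset\operatorname{Aut}A_j$, and put $K^L=\bigoplus_jL_j\wr\mathfrak S_\infty$. Define admissibility for $K^L$ using the subgroups that act only on cells outside $\Omega_n$. This covers Neretin's remaining pairs, including $(\mathfrak S_{k\infty},\mathfrak S_k\wr\mathfrak S_\infty)$ for every $k$, and the tame representations of wreath products in [DO].

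**Corollary 12.** *Theorem 1 holds for $(G,K^L)$, with $\omega$ restricted to the minimal vacua in which $L_j$ fixes $\xi_j$ for every $j$.*

*Proof.* Admissibility for $K^L$ implies admissibility for $K$. By Proposition 3, a $K_n$-fixed vector $v$ of $\mathcal H(\omega,\sigma)$ lies in $\mathcal F^\sigma(\Omega_n)$. An element $l\in L_j$ acting on a new cell sends $v\,\xi_j$ to $v\,(l\xi_j)$. So it fixes a nonzero $v$ exactly when it fixes $\xi_j$. ∎

### 6.3. The cases $d=2$ and $d=3$

For $d=2$ we have $\xi\in(V_1\otimes V_2)\oplus V_{12}$. The squared even and odd Schmidt coefficients of the first component are Thoma's parameters $\alpha_i$ and $\beta_i$. The squared norm of the second component is $1-\sum\alpha_i-\sum\beta_i$. The stabilizer of $\xi$ is a product of groups $U(m)$, where $m$ runs over the multiplicities of the distinct nonzero $\alpha$'s and of the distinct nonzero $\beta$'s. Irreducible representations of $U(m)$ correspond to pairs of Young diagrams with at most $m$ rows in total. Theorem 1 thus reproduces the Olshanski–Okounkov list.

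For $d=3$, each $V_B$ with $|B|\ge2$ occurs in only one summand of $\mathcal F(\{1,2,3\})$. The component of $\xi$ in $V_c\otimes V_{\{1,2,3\}\setminus\{c\}}$ is determined, up to isomorphism, by its reduced density operator on $V_c$. So the Thoma parameters of the trisymmetric group are an even tensor $\xi_0\in V_1\otimes V_2\otimes V_3$ and three even positive trace-class operators $\rho_c$ on $V_c$, subject to
$$\|\xi_0\|^2+\operatorname{tr}\rho_1+\operatorname{tr}\rho_2+\operatorname{tr}\rho_3\le1.$$
The spaces $V_c$ are taken minimal, and the data are considered up to even unitaries of the $V_c$.
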